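\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[body={15cm,21.5cm},centering]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\renewcommand{\d}{\,\mathrm d}
\newcommand{\Ihd}{I_{h,\Delta}}
\newcommand{\vk}{I^{\mathrm{vK}}_{h,\Delta}}
\newcommand{\gd}{g_\Delta}
\newcommand{\Q}{\mathcal Q}
\newcommand{\I}{\mathcal I}
\newcommand{\FvK}{F\"oppl--von K\'arm\'an }

\title[Symmetry and energy expansion for a single disclination]
{Symmetry of minimizers and energy expansion for a single disclination in a thin elastic sheet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study an elastic disc of thickness $h$ with one positive disclination and a free
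boundary. In the geometrically nonlinear plate model, the minimal energy has been known up
to an error $O(h^2)$. We identify the term of order $h^2$ for every deficit. For deficits
below an absolute threshold and every thickness, we prove that the minimizer is unique up
to Euclidean motions and rotationally symmetric, and we compute the next term of the
energy, which has order $h^{7/2}$. In the \FvK model, symmetry, uniqueness and the
three-term expansion hold without any restriction on the deficit.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Setup and previous work}
A positive disclination is the defect that remains in an elastic disc when a wedge is cut
out and the gap is closed. The sheet then carries the metric of a cone. If it is thin and
its boundary is free, it buckles into a conical shape with a rounded tip \cite{SN}.

M\"uller and Olbermann \cite{MO} analyzed rotationally symmetric configurations in the
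\FvK approximation. They pointed out that it was not known whether global minimizers have
this symmetry. Lower bounds without symmetry were developed by Olbermann
\cite{O16,O17,O18}. In \cite{O17} he determined the leading term of the minimal energy, in
a nonlinear plate model and in the \FvK model, with an error $O(h^2\log|\log h|)$. In
\cite{O18} he reduced the error in the nonlinear model to $O(h^2)$, and showed that
minimizers converge to the cone away from the tip. To our knowledge these are the sharpest
results so far.

An error $O(h^2)$ is as large as the whole energy of the tip, so these results determine
neither the shape of the tip nor its energy. Both are the subject of the present paper.

\subsection{Statement of results}
We use the models of \cite{O17}. Let $B_R=\{x\in\R^2:|x|<R\}$, $\hat x=x/|x|$ and
$\hat x^\perp=(-x_2,x_1)/|x|$. For $0<\Delta<1$ and $y\in W^{2,2}(B_1;\R^3)$, set
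\[
\gd=\mathrm{Id}-\Delta^2\hat x^\perp\otimes\hat x^\perp,\qquad g_y=Dy^TDy,\qquad
\Ihd(y)=\int_{B_1}|g_y-\gd|^2+h^2|D^2y|^2\d x .
\]
The energy estimate of \cite{O18} reads
\begin{equation}\label{eq:known}
\min\Ihd=2\pi\Delta^2h^2|\log h|+O(h^2)\qquad\text{as }h\to0 .
\end{equation}
Write $\I(y;G)=\int_G|g_y-\gd|^2+|D^2y|^2\d x$ for $G\subset\R^2$.

\begin{theorem}\label{thm:1}
Let $0<\Delta<1$. For every $y\in W^{2,2}_{\rm loc}(\R^2;\R^3)$, the limit
\[
\I_{\rm ren}(y)=\lim_{R\to\infty}\big(\I(y;B_R)-2\pi\Delta^2\log R\big)
\]
exists in $(-\infty,\infty]$. The functional $\I_{\rm ren}$ attains a finite minimum
$c(\Delta)$, and
\[
\min\Ihd=2\pi\Delta^2h^2|\log h|+c(\Delta)h^2+o(h^2)\qquad\text{as }h\to0 .
\]
If $y_h$ minimizes $\Ihd$ then, up to translations and subsequences, $h^{-1}y_h(h\,\cdot)$
converges strongly in $W^{2,2}_{\rm loc}$ to a minimizer of $\I_{\rm ren}$.
\end{theorem}

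This follows from a local form of the lower bound in \cite{O18}. Our main results go
further and identify the minimizer. We call $y$ \emph{radial} if it has the form
$y(x)=(\beta(|x|)x,z(|x|))$.

\begin{theorem}\label{thm:2}
There is $\Delta_0>0$ such that the following holds for $0<\Delta\le\Delta_0$. For every
$h>0$, the functional $\Ihd$ has a radial minimizer $y_*$, and every minimizer equals
$Oy_*+y_0$ with $O\in O(3)$, $y_0\in\R^3$. For all $y$,
\begin{equation}\label{eq:stab}
\Ihd(y)-\Ihd(y_*)\ge\|g_y-g_{y_*}\|_{L^2(B_1)}^2 .
\end{equation}
As $h/\Delta\to0$, uniformly in $\Delta$,
\begin{equation}\label{eq:exp}
\min\Ihd=2\pi\Delta^2h^2|\log h|+c(\Delta)h^2
-\big(\pi+o(1)\big)\Delta^{1/2}(1-\Delta^2)^{1/4}h^{7/2}.
\end{equation}
\end{theorem}

The \FvK energy of $(u,v)\in W^{1,2}(B_1;\R^2)\times W^{2,2}(B_1)$ is
\[
\vk(u,v)=\int_{B_1}|\mathsf e(u,v)|^2+h^2|D^2v|^2\d x,\quad
\mathsf e(u,v)=2\,\mathrm{sym}Du+Dv\otimes Dv+\Delta^2\hat x^\perp\otimes\hat x^\perp .
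\]
It is unchanged if we replace $v$ by $-v$, add a constant to $v$, add an infinitesimal
rigid motion to $u$, or apply a tilt
$(u,v)\mapsto(u-v\mathbf p-\frac12(\mathbf p\cdot x)\mathbf p,\ v+\mathbf p\cdot x)$ with
$\mathbf p\in\R^2$.

\begin{theorem}\label{thm:3}
For all $\Delta,h>0$, the minimizer of $\vk$ is unique up to these invariances, and can be
taken of the form $u=u(|x|)\hat x$, $v=v(|x|)$. There is an absolute constant $c_0$ such
that, as $h/\Delta\to0$,
\begin{equation}\label{eq:expvk}
\min\vk=2\pi\Delta^2h^2\log\frac\Delta h+c_0\Delta^2h^2-\big(\pi+o(1)\big)\Delta^{1/2}h^{7/2}.
\end{equation}
Moreover, $\min\Ihd\ge\min\vk$ for all $0<\Delta<1$ and $h>0$. Hence
$c(\Delta)\ge2\pi\Delta^2\log\Delta+c_0\Delta^2$, and the difference of the two sides is
$o(\Delta^2)$ as $\Delta\to0$.
\end{theorem}

Thus the symmetry question is settled completely in the \FvK model. In the nonlinear model
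we expect Theorem \ref{thm:2} to hold for all $\Delta<1$, but we do not prove this, and our
$\Delta_0$ is not explicit. For any $\Delta$, Lemma \ref{lem:reduction} below reduces
symmetry and uniqueness to pointwise inequalities for the radial minimizer.

\subsection{Scientific context}
Scaling laws for conical sheets have been extended recently in several directions.
Kupferman, Maor and Padilla-Garza \cite{KMP} treat disclinations of both signs in
three-dimensional elasticity, and Conti and Dondl \cite{CD} treat clamped developable
cones. Their bounds hold up to multiplicative constants. Rotational symmetry of the data
does not force symmetry of minimizers: for an indented cone it can fail \cite{COT}.

The constant $c(\Delta)$ is analogous to the core energy of a Ginzburg--Landau vortex. A
renormalized energy for radial \FvK configurations was introduced in \cite{MO}. The term of
order $h^{7/2}$ comes from a layer of width $h^{1/2}$ at the free edge. Such layers were
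described by formal asymptotics in \cite{ESK}.

\subsection{Duality and rigidity}
The membrane energy is convex in the metric, and the metric is quadratic in $y$. So a
critical point is a global minimizer if the bending form, corrected by the stress of that
critical point, is nonnegative. This principle is known in plate theory (see \cite{Bo}),
and a similar expansion gives uniqueness in Ginzburg--Landau theory \cite{INSZ}. The
difficulty is to verify its hypothesis, since the stress is partly compressive and is not
known explicitly.

We do so in two steps. First, we write the form as a sum of squares, whose weights are
positive if the meridians of the radial minimizer are less curved than its parallels.
Second, we prove this curvature inequality in the \FvK model by a maximum principle for a
modified first integral, in the spirit of a priori bounds for fourth order equations
\cite{PT}. It passes to the nonlinear model, with a harmless error, by compactness and
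estimates that are uniform in $h$.

\subsection{Notation and plan of the paper}
Let $(r,\theta)$ be polar coordinates. Throughout,
\[
\e=\Delta^2,\quad\gamma=\sqrt{1-\e},\quad t=\log\frac{\sqrt2\Delta r}h,\quad
T=\log\frac{\sqrt2\Delta}h,\quad\omega=e^{2t},\quad w=\frac\omega\e=\frac{2r^2}{h^2}.
\]
A dot denotes $\partial_t=r\partial_r$. Integrals without a domain are taken over
$t\in(-\infty,T)$, and $H^k=W^{k,2}$. Constants $C$ are absolute unless stated otherwise.
We will use
\begin{equation}\label{eq:hess}
r^2|D^2f|^2=|\partial_tf_{,r}|^2+2|\partial_t(f_{,\theta}/r)|^2+|f_{,r}+f_{,\theta\theta}/r|^2 .
\end{equation}
Section \ref{sec:sos} contains the sum-of-squares identity, and Section \ref{sec:thm1} the
proof of Theorem \ref{thm:1}. Section \ref{sec:vk} treats the \FvK model. Theorem
\ref{thm:2} and the expansion \eqref{eq:expvk} are proved in Section \ref{sec:nl}.

\section{A sum-of-squares identity for the stressed bending form}\label{sec:sos}

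Let $S=(S_r,S_\theta)$ be smooth on $(-\infty,T]$, with $S=O(|t|e^{2t})$ as $t\to-\infty$.
We always write
\[
U=S_r+1,\qquad V=S_\theta-1 .
\]
The quadratic form
\[
\Q(f)=\int_{B_1}|D^2f|^2+r^{-2}\big(S_rf_{,r}^2+S_\theta(f_{,\theta}/r)^2\big)\d x
\]
is continuous on $W^{2,2}(B_1)$ and is diagonalized by Fourier series in $\theta$. If
$f=f(r)$ and $a=f_{,r}$, then $\Q(f)=2\pi Q_0(a)$. If $f=rb(t)\cos k\theta$ or
$f=rb(t)\sin k\theta$ with $k\ge1$, and $a=b+\dot b$, then $\Q(f)=\pi Q_k(b)$. Here
$Q_k=\int\rho_k\d t$ and, by \eqref{eq:hess},
\[
\rho_k=\dot a^2+2k^2\dot b^2+(a-k^2b)^2+S_ra^2+k^2S_\theta b^2 .
\]
The natural domains are $a\in H^1$ for $k=0$, $\dot b\in H^1$ for $k=1$, and $b\in H^2$ for
$k\ge2$. Let $\chi$ be the solution of $\ddot\chi=U\chi$ given by
\begin{equation}\label{eq:volterra}
\chi(t)=e^t+\int_{-\infty}^t\sinh(t-\tau)S_r(\tau)\chi(\tau)\d\tau .
\end{equation}
Then $e^{-t}\chi\to1$ and $e^{-t}\dot\chi\to1$ at $-\infty$, and every solution that is
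bounded at $-\infty$ is a multiple of $\chi$.

\begin{lemma}\label{lem:chi}
If $Q_0\ge0$, then $\chi>0$ on $(-\infty,T]$, $\dot\chi(T)\ge0$, and all null vectors of
$Q_0$ are multiples of $\chi$.
\end{lemma}
\begin{proof}
A null vector minimizes $Q_0$, so it solves $\ddot a=Ua$ with $\dot a(T)=0$. If
$\chi(t_0)=0$, then $\chi1_{(-\infty,t_0)}$ is a null vector. This forces
$\dot\chi(t_0)=0$, which is impossible. Finally, $\chi(T)\dot\chi(T)=Q_0(\chi)\ge0$.
\end{proof}

\begin{lemma}\label{lem:sos}
Suppose that on some interval
\begin{equation}\label{eq:ric}
\begin{aligned}
\dot\lambda&=U-\lambda^2,&
\dot n&=2n+V+2-\mu^2-2(1-\mu)(1+\nu)^2,\\
\dot\mu&=-n-\mu-\lambda\mu+2(1-\mu)\nu,\quad&
\dot\nu&=(\lambda-\nu)(1+\nu)+\mu .
\end{aligned}
\end{equation}
Set $p=\dot b-\nu b$, $K=k^2-1$ and $\Theta=\dot a-\lambda a-k^2\mu b$. Then
\begin{equation}\label{eq:sos}
\rho_k=\frac{\mathrm d}{\mathrm dt}\Big[\lambda a^2+k^2\big(2\mu ab+(n-1)b^2\big)\Big]
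+\Theta^2+k^2K(1-\mu^2)b^2+2k^2(1-\mu)p^2 .
\end{equation}
For $k\ge1$, we also have $\Theta=\dot p+(1+\nu-\lambda)p-K\mu b$.
\end{lemma}
\begin{proof}
Insert $\dot b=a-b$ in \eqref{eq:sos}. The coefficients of $\dot a^2$, $a\dot a$ and
$b\dot a$ agree identically. Those of $a^2$, $ab$ and $b^2$ agree by the equations for
$\lambda$, $\mu$ and $n$, respectively. The last claim follows from $a=p+(1+\nu)b$ and the
equation for $\nu$.
\end{proof}

\begin{definition}
Let $Q_0\ge0$. A \emph{calibration} is a solution $(\lambda,\mu,n,\nu)$ of \eqref{eq:ric}
on $(-\infty,T]$ with $\lambda=\dot\chi/\chi$, which tends to $(1,-1,2,0)$ at $-\infty$ and
satisfies
\[
\mu=-\lambda(1+\nu),\qquad n-1=\lambda(1+\nu)^2\qquad\text{at }t=T .
\]
\end{definition}

\begin{proposition}\label{prop:pos}
There is an absolute constant $\eta_0>0$ with the following property. Let $Q_0\ge0$, and
suppose that there is a calibration with $\mu<1$. Then $Q_1\ge0$, and its null vectors
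satisfy $\dot b=\nu b$. Moreover, $Q_k(b)>0$ for all $k\ge2$ and $b\ne0$ if one of the
following conditions holds:
\begin{itemize}
\item[(a)] $\int S_\theta b^2\ge-\int(\frac12\dot b^2+\frac32b^2)$ for all $b\in H^1$.
\item[(b)] $\lambda(T)=0$, and for some $t_-\le T-1$ we have $\mu>-1$ on $[t_-,T]$, while
$-1-\eta_0\le\mu\le-\frac12$ and $|\lambda|\le2$ on $(-\infty,t_-+1]$.
\end{itemize}
In particular, \emph{(b)} holds if $\lambda(T)=0$ and $|\mu|<1$ everywhere.
\end{proposition}
\begin{proof}
Let $k=1$. The bracket in \eqref{eq:sos} equals $\lambda p^2\ge0$ at $T$. If
$rb\cos\theta$ is smooth on $\overline{B_1}$, then $a$ and $b$ have the same limit at
$-\infty$, so the bracket tends to zero there. Hence $Q_1(b)\ge2\int(1-\mu)p^2$. This
extends to all $b$ by density and Fatou's lemma.

Let $k\ge2$, so that $K\ge3$. Under (a), the claim follows from
\[
Q_k(b)=Q_1(b)+K\int2\dot b^2-2b\dot b+(K+S_\theta)b^2
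\ge K\int\dot b^2+(2+S_\theta)b^2 .
\]

Under (b), the bracket vanishes at both ends. Let $\zeta=\min\{1,(t_-+1-t)_+\}^2$. We
multiply the second formula for $\Theta$ by $\zeta b$ and integrate by parts:
\[
K\int\zeta(-\mu)b^2=\int\zeta b\Theta+\zeta p^2+\big(\dot\zeta+\zeta(\lambda-1)\big)bp .
\]
On the support of $\zeta$ we have $-\mu\ge\frac12$ and
$|\dot\zeta+\zeta(\lambda-1)|\le5\sqrt\zeta$. Young's inequality gives an absolute constant
$C_0\ge1$ with
\[
K^2\int\zeta b^2\le C_0\Big(\int\Theta^2+K\int_{-\infty}^{t_-+1}p^2\Big).
\]
On $(-\infty,t_-]$ we have $\zeta=1$ and $k^2K(1-\mu^2)\ge-4\eta_0K^2$. With
$\eta_0=1/(8C_0)$, the identity \eqref{eq:sos} therefore yields
\[
Q_k(b)\ge\frac{K^2}{2C_0}\int\zeta b^2+k^2K\int_{t_-}^T(1-\mu^2)b^2>0 .\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:1}}\label{sec:thm1}

\begin{lemma}\label{lem:annulus}
For $1\le\rho<R$ and $y\in W^{2,2}(B_R;\R^3)$,
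\[
\I(y;B_R\setminus B_\rho)\ge2\pi\Delta^2\log(R/\rho)-C/\rho .
\]
\end{lemma}
\begin{proof}
We may assume that $y$ is smooth. Let $a=y_{,r}$ and $b=y_{,\theta}/r$, so that
$a_{,\theta}=b+\dot b$. Define the angular averages $s_r=\fint|a|^2-1$ and
$s_\theta=\fint|b|^2-\gamma^2$. Since $\fint b=0$, Wirtinger's inequality and
\eqref{eq:hess} give
\[
r^2\fint|D^2y|^2\ge\fint|a+b_{,\theta}|^2\ge\fint\big(|a|^2-2a_{,\theta}\cdot b+|b|^2\big)
=\e+s_r-s_\theta-\dot s_\theta .
\]
Let $\zeta=\min\{1,\rho\log(r/\rho),\rho\log(R/r)\}$. We multiply by $\zeta$, integrate by
parts and add the membrane term:
\begin{align*}
\frac1{2\pi}\I(y;B_R\setminus B_\rho)
&\ge\int_\rho^R\Big(r^2(s_r^2+s_\theta^2)+\zeta(\e+s_r)+(\dot\zeta-\zeta)s_\theta\Big)\frac{\mathrm dr}r\\
&\ge\int_\rho^R\Big(\e\zeta-\frac{\zeta^2+(\dot\zeta-\zeta)^2}{4r^2}\Big)\frac{\mathrm dr}r .
\end{align*}
We have $|\dot\zeta|\le\rho$, and $\{\zeta<1\}$ has measure at most $2/\rho$ with respect
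to $\mathrm dr/r$. The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Let $F(R)=\min\I(\cdot\,;B_R)-2\pi\Delta^2\log R$. The minimum exists by the direct method,
and $\min\Ihd=h^2\min\I(\cdot\,;B_{1/h})$ by scaling. By Lemma \ref{lem:annulus},
$F(R)\ge F(\rho)-C/\rho$ for $R>\rho$. By \eqref{eq:known}, $F$ is bounded above. So $F$
has a finite limit $c(\Delta)$. The same almost-monotonicity shows that $\I_{\rm ren}$ is
well defined, and clearly $\I_{\rm ren}\ge c(\Delta)$.

Let $y_R$ minimize $\I(\cdot\,;B_R)$. Lemma \ref{lem:annulus} gives
\[
\I(y_R;B_\rho)\le2\pi\Delta^2\log\rho+F(R)+C/\rho .
\]
After translations, a subsequence converges weakly in $W^{2,2}_{\rm loc}$, and hence
strongly in $W^{1,4}_{\rm loc}$, to some $y$. With
$d(\rho)=\limsup_R\|D^2(y_R-y)\|^2_{L^2(B_\rho)}$, we obtain
\[
\I(y;B_\rho)-2\pi\Delta^2\log\rho+d(\rho)\le c(\Delta)+C/\rho .
\]
The function $d$ is nondecreasing. Letting $\rho\to\infty$ gives
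$\I_{\rm ren}(y)=c(\Delta)$ and $d=0$.
\end{proof}

\section{The \FvK setting -- Symmetry and uniqueness}\label{sec:vk}

For $u=\e\xi(t)x$ and $v=v(r)$ with $v_{,r}=\Delta\psi(t)$, the strain $\mathsf e(u,v)$ is
diagonal in the frame $\hat x,\hat x^\perp$. Its entries are $\e\sigma_r$ and
$\e\sigma_\theta$, where
\[
\sigma_r=2(\xi+\dot\xi)+\psi^2,\qquad\sigma_\theta=2\xi+1 .
\]
Moreover, $\vk(u,v)=2\pi\e h^2E_0(\xi,\psi)$ with
\[
E_0(\xi,\psi)=\int\frac\omega2(\sigma_r^2+\sigma_\theta^2)+\dot\psi^2+\psi^2\d t .
\]
By the direct method, $E_0$ attains its minimum $m_0(T)$ among all $\psi\in H^1$ and
$\xi,\dot\xi\in L^2(\omega\d t)$. We may take $\psi\ge0$. With $S=\omega\sigma$, a
minimizer satisfies
\begin{gather}
\ddot\psi=U\psi,\qquad\dot S_r=S_r+S_\theta,\qquad
\sigma_r-\sigma_\theta-\dot\sigma_\theta=\psi^2-1,\label{eq:vk}\\
\dot\psi(T)=S_r(T)=0 .\label{eq:vkbc}
\end{gather}
It also satisfies $Q_0\ge0$. Indeed, for $a\in H^1$ and $\tau>0$, replacing $\psi$ by
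$(\psi^2+\tau a^2)^{1/2}$ increases $E_0$ by at most $\tau Q_0(a)+O(\tau^2)$.

\begin{proposition}\label{prop:max}
Let $T\le\infty$, and let $\psi\ge0$ and $\sigma$ solve \eqref{eq:vk}, with $\psi\in H^1$
and $\sigma\in L^2(\omega\d t)$ near $-\infty$. If $T<\infty$, assume \eqref{eq:vkbc}. Then
$S=O(|t|e^{2t})$ at $-\infty$, and $q=\dot\chi/\chi$ has the following properties.
\begin{itemize}
\item[(i)] If $T<\infty$, $\psi\equiv0$ and $Q_0\ge0$, then $S_\theta\ge-1$ and $q>-1$.
\item[(ii)] Let $\psi\not\equiv0$. If $T=\infty$, assume also that $\psi$ is bounded and
$\limsup_{t\to\infty}|q|<1$. Then $|q|<1$ everywhere.
\end{itemize}
\end{proposition}
\begin{proof}
Let $P=\sigma_r+\sigma_\theta$. By \eqref{eq:vk},
\begin{equation}\label{eq:P}
\dot q=U-q^2,\qquad\dot U=\omega P,\qquad\dot P=1-\psi^2 .
\end{equation}
Thus $P=O(|t|)$. Since $S_r$ is integrable near $-\infty$, we have
$S_r=\int_{-\infty}^t\omega P$. This gives the bound on $S$.

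(i) Here \eqref{eq:P} and \eqref{eq:vkbc} give $S_r=\frac\omega2(t-T)$ and
$S_\theta=\frac\omega2(t-T+1)$. From $0\le Q_0(e^{t-T})=1-e^{2T}/32$, we get
$S_\theta\ge-\frac14e^{2T-3}\ge-8e^{-3}>-1$. Since $\dot q\le1-q^2$, a value $q\le-1$ would
persist up to $T$. This contradicts $q(T)\ge0$.

(ii) Now $\psi$ is a positive multiple of $\chi$, it has no zeros, and $q=\dot\psi/\psi$.
Define
\[
\Pi=\dot\psi^2+U(1-\psi^2)=q^2+(1-\psi^2)\dot q .
\]
By \eqref{eq:vk} and \eqref{eq:P},
\begin{equation}\label{eq:Pi}
\dot\Pi=\omega P\dot P .
\end{equation}
Suppose that $|q|\ge1$ somewhere. We have $q\to1$ at $-\infty$, and $|q|<1$ near $T$. So
$q^2$ attains its supremum $\Pi_0\ge1$ at an interior point $t_0$. There $\dot q=0$, and
hence $\Pi(t_0)=\Pi_0$.

There is $T'>t_0$ with $\Pi(T')<1$. If $T<\infty$, take $T'=T$, where $\Pi=1-\psi^2$. If
$T=\infty$, use a sequence tending to infinity along which $\dot q\to0$.

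Let $J$ be a component of $\{\psi\ne1\}\cap(-\infty,T')$. On $J$, the function $P$ is
strictly monotone. By \eqref{eq:Pi}, $\Pi$ is therefore first strictly decreasing and then
strictly increasing, where either part may be empty. At each end of $J$ we have
$\Pi\le\Pi_0$, because $\Pi\to1$ at $-\infty$, $\Pi=q^2$ where $\psi=1$, and $\Pi(T')<1$.
So $\Pi<\Pi_0$ in $J$.

It follows that $\psi(t_0)=1$, and that $t_0$ is a local maximum of both $\Pi$ and $q^2$.
At $t_0$ we have $\dot P=\dot q=0$ and $\ddot P=-2q\ne0$. The second derivative tests give
\[
0\ge\ddot\Pi=-2\omega Pq,\qquad0\ge q\ddot q=\omega Pq .
\]
Hence $P(t_0)=0$. But then $P^2$ has a strict local minimum at $t_0$, and by \eqref{eq:Pi}
so has $\Pi$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}, except for the asymptotic statements]
Let $(u_*,v_*)$ correspond to a minimizer of $E_0$, and let
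$\mathsf e_*=\mathsf e(u_*,v_*)$. By \eqref{eq:vk} and \eqref{eq:vkbc},
$(\lambda,\mu,n,\nu)=(q,-q,U+q,0)$ is a calibration. By Proposition \ref{prop:max},
Proposition \ref{prop:pos} applies, with (a) if $\psi\equiv0$ and with (b) otherwise. So
$\Q\ge0$, and every null vector of $\Q$ is the sum of an affine function and a function of
$r$ whose derivative is a multiple of $\chi$. Also, $\Q(v_*)=0$.

By \eqref{eq:vk} and \eqref{eq:vkbc}, $\mathsf e_*$ is divergence free and has zero
traction on $\partial B_1$. The origin does not contribute, because
$\mathsf e_*=O(|\log r|)$. Hence $\int_{B_1}\mathsf e_*:Du=0$ for all $u$. Expanding the
square, we find
\[
\vk(u,v)=\|\mathsf e(u,v)-\mathsf e_*\|_{L^2}^2+h^2\Q(v)+\mathsf m,\qquad
\mathsf m=\int_{B_1}2\e\,\mathsf e_*:\hat x^\perp\otimes\hat x^\perp-|\mathsf e_*|^2\d x .
\]
So $(u_*,v_*)$ is a global minimizer, and $\min\vk=\mathsf m$.

Any other minimizer has $\mathsf e(u,v)=\mathsf e_*$ and $\Q(v)=0$. After a tilt, $v=v(r)$
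and $v_{,r}$ is a multiple of $\chi$. Averaging the diagonal entries of
$\mathsf e(u,v)=\mathsf e_*$ over $\theta$ and using the last equation of \eqref{eq:vk}, we
get $v_{,r}^2=\e\psi^2$. Thus $v=\pm v_*$ up to a constant, and $\mathrm{sym}D(u-u_*)=0$.
This proves uniqueness.

Finally, the choice $u=x$ shows $\int_{B_1}\mathrm{tr}\,\mathsf e_*=0$. The same expansion
then gives, for every $y$,
\[
\Ihd(y)=\|g_y-\gd-\mathsf e_*\|_{L^2}^2+h^2\sum_{i=1}^3\Q(y_i)+\mathsf m\ge\mathsf m .\qedhere
\]
\end{proof}

\section{The nonlinear model -- Proof of Theorem \ref{thm:2}}\label{sec:nl}

\subsection{The radial problem}
For a radial map $y=(\beta x,z)$, we regard $\beta$ and $\phi=z_{,r}$ as functions of $t$,
and set
\begin{gather*}
\alpha=\beta+\dot\beta,\qquad s_r=\alpha^2+\phi^2-1,\qquad s_\theta=\beta^2-\gamma^2,\qquad
S=ws,\qquad M=\tfrac w2|s|^2,\\
\kappa=\phi^2+\dot\beta^2=\e+s_r-s_\theta-\dot s_\theta .
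\end{gather*}
Then
\[
\Ihd(y)=2\pi h^2\int L\d t,\qquad L=M+\dot\alpha^2+\dot\phi^2+2\dot\beta^2+\kappa .
\]
Let $m_\e(T)$ be the minimum of $\int L$. From now on, $y_*$ is a minimizer among radial
maps, with $\phi\ge0$.

Radial maps are the fixed points of an isometric action of $O(2)$ that preserves $\Ihd$. So
$y_*$ is a critical point of $\Ihd$, by the principle of symmetric criticality \cite{Pa}.
Its bi-Laplacian is the divergence of a field that lies in every $L^p$, $p<\infty$. Hence
$y_*$ is $C^2$ near the origin. Therefore $\beta$ has a limit at $-\infty$, the functions
$\dot\alpha,\dot\beta,\phi,\dot\phi$ are $O(e^t)$, and $S=O(e^{2t})$. The Euler--Lagrange
equations, in which the second one defines $Z$, are
\begin{gather}
\ddot\phi=U\phi,\qquad\ddot\alpha=U\alpha-Z,\qquad\dot N=Z+V\beta,\qquad N=Z+2\dot\beta,\label{eq:EL}\\
\dot\alpha(T)=\dot\phi(T)=0,\qquad N(T)=\beta(T).\label{eq:BC}
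\end{gather}
The function $Y=N-\beta$ solves $\dot Y=Y-3\dot\beta+S_\theta\beta$, so $Y\to0$ at
$-\infty$. As in Section \ref{sec:vk}, we have $Q_0\ge0$. Thus $\phi$ is a multiple of
$\chi>0$. Wherever $\beta\ne0$, define
\begin{equation}\label{eq:cal}
\lambda=\frac{\dot\chi}\chi,\qquad\mu=\frac{\dot\alpha-\lambda\alpha}\beta,\qquad
\nu=\frac{\dot\beta}\beta,\qquad n=\frac N\beta-\mu(1+\nu).
\end{equation}
Differentiating and using \eqref{eq:EL}, we see that these functions solve \eqref{eq:ric}.
If $\inf\beta>0$, they form a calibration, by \eqref{eq:BC} and the limits above. If
$\phi\not\equiv0$, then $\lambda(T)=0$, and $-\mu$ is the ratio of the radial to the
angular entry of the second fundamental form in the frame $\hat x,\hat x^\perp$.

\begin{lemma}\label{lem:reduction}
Let $0<\Delta<1$ and $h>0$. Suppose that $\inf\beta>0$, that $\mu<1$, and that \emph{(a)}
or \emph{(b)} of Proposition \ref{prop:pos} holds. Then \eqref{eq:stab} holds, and $y_*$ is
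the unique minimizer of $\Ihd$ up to Euclidean motions.
\end{lemma}
\begin{proof}
Since $y_*$ is critical, $\Q(y_{*,i})=0$ for each $i$. Expanding the square gives
\[
\Ihd(y)-\Ihd(y_*)=\|g_y-g_{y_*}\|_{L^2}^2+h^2\sum_{i=1}^3\Q(y_i),
\]
and $\Q\ge0$ by Proposition \ref{prop:pos}. If $y$ is a minimizer, then $g_y=g_{y_*}$ and
each $y_i$ is a null vector of $\Q$. So
\[
y=y_0+r\beta(v_1\cos\theta+v_2\sin\theta)+\tilde z(r)v_3,\qquad\tilde z_{,r}=\chi,
\]
with $y_0,v_1,v_2,v_3\in\R^3$. The angular entry of $g_y=g_{y_*}$ shows that $v_1,v_2$ are
orthonormal. Since $\alpha\ne0$ near the origin, the radial entry shows that
$v_3\perp v_1,v_2$ and $|v_3|\chi=\phi$.
\end{proof}

\subsection{Estimates away from the core}
In this subsection $\e\le\frac12$ and $T\ge1$. Completing squares as in \cite{MO}, we write
\begin{equation}\label{eq:LX}
L=X+\e-\frac1w-\dot s_\theta,\qquad X=\dot\alpha^2+\dot\phi^2+2\dot\beta^2+\frac{U^2+V^2}{2w}.
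\end{equation}

\begin{lemma}\label{lem:energy}
We have $\int_{-\infty}^0L+\int_0^TX\le C\e$.
\end{lemma}
\begin{proof}
The competitor $\beta=\gamma$, $\phi=\sqrt\e\min\{e^t,1\}$ gives $m_\e(T)\le\e(T+2)$. By
\eqref{eq:LX}, the quantity to be estimated is at most $3\e+s_\theta(T)-s_\theta(0)$. Since
$\kappa\ge0$, we have $\dot s_\theta\le\e+s_r-s_\theta$. Using this on $[0,1]$ and on
$[T-1,T]$, we get
\[
s_\theta(T)-s_\theta(0)\le2\e+C\|s\|_{L^2(0,T)}\le C\e+C\Big(\e\int_0^TX\Big)^{1/2}.
\]
The claim follows by Young's inequality.
\end{proof}

For an interval $J\subset[0,T]$ with $1\le|J|\le10$, let $\|\cdot\|$ and $\|\cdot\|_\infty$
be the norms of $L^2(J)$ and $L^\infty(J)$. Set
\[
\Omega=\max_J\omega,\qquad x_J=\Big(\frac1\e\int_JX+\frac1\Omega\Big)^{1/2}.
\]
By Lemma \ref{lem:energy}, $x_J\le C$. We will use the Gagliardo--Nirenberg inequalities in
the following form, on intervals of length comparable to one: if $\|F\|\le A$ and
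$\|\ddot F\|\le C(\Omega^{1/2}A+\|\dot F\|)$, then
\begin{equation}\label{eq:GN}
\|\dot F\|\le C\Omega^{1/4}A,\qquad\|F\|_\infty\le C\Omega^{1/8}A,\qquad
\|\dot F\|_\infty\le C\Omega^{3/8}A .
\end{equation}
We also need the Wronskian $W=\alpha\dot\phi-\phi\dot\alpha$. It satisfies $\dot W=Z\phi$,
and $W=-\mu\beta\phi$ where $\beta\ne0$.

\begin{lemma}\label{lem:interp}
For every such $J$, we have $\kappa\le C\e$ on $J$, and
\begin{equation}\label{eq:i1}
\|s\|\le C\e\Omega^{-1/2}x_J,\qquad\|\dot s_\theta\|\le C\e\Omega^{-1/4}x_J,\qquad
\|s_\theta\|_\infty\le C\e\Omega^{-3/8}x_J .
\end{equation}
There is an absolute constant $t_1$ such that, if $J\subset[t_1,T]$, then
$\frac12\le|\beta|\le2$ and $\frac12\le\phi/\sqrt\e\le2$ on $J$, and
\begin{gather}
|s|+|\phi^2/\e-1|\le C\Omega^{-1/8},\qquad\dot\beta^2\le C\e\Omega^{-1/4}\qquad\text{on }J,\label{eq:i2}\\
\|\lambda\|+\|\mu\|\le Cx_J,\qquad\|N\|\le C\Omega^{1/4}x_J,\qquad
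\|\mu\|_\infty\le C\Omega^{1/8}x_J .\label{eq:i3}
\end{gather}
\end{lemma}
\begin{proof}
The definition of $X$ gives the bound on $\|s\|$, and also
\[
\|V\|\le C\Omega^{1/2}x_J,\qquad
\|\dot\phi\|+\|\dot\alpha\|+\|\dot\beta\|+\|\ddot\beta\|\le C\sqrt\e\,x_J .
\]
Testing $\kappa=\e+s_r-s_\theta-\dot s_\theta$ with a bump function gives
$\min_J\kappa\le C\e$. The oscillation of $\sqrt\kappa=|(\phi,\dot\beta)|$ on $J$ is at
most $C\sqrt\e$. Hence $\kappa\le C\e$ and $\|\dot\kappa\|\le C\e x_J$.

Let $F=s_\theta-\int_{\min J}^t(s_r-s_\theta)$, so that $\dot F=\e-\kappa$. We apply
\eqref{eq:GN} with $A=C\e\Omega^{-1/2}x_J$. This proves \eqref{eq:i1} and
$\|\kappa-\e\|_\infty\le C\e\Omega^{-1/8}$.

For large $t_1$, we obtain $\frac12\le|\beta|\le2$. Then
$\|\dot\beta\|\le C\e\Omega^{-1/4}x_J$, and
\[
\|\dot\beta\|_\infty^2\le C\|\dot\beta\|(\|\dot\beta\|+\|\ddot\beta\|)\le C\e\Omega^{-1/4}.
\]
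Since $\phi^2=\kappa-\dot\beta^2$ and $s_r=s_\theta+2\beta\dot\beta+\kappa-\e$, we get
\eqref{eq:i2}. In particular $\lambda=\dot\phi/\phi$, and the first bound in \eqref{eq:i3}
follows.

Finally, use the variable $\tau$ with $\mathrm d\tau=\e^{-1/2}\phi\d t$, and let
$F=\e^{-1/2}(W+2\int_{\min J}^t\phi\dot\beta)$. Then $\|F\|\le Cx_J$, $\partial_\tau F=N$
and $\partial_\tau^2F=(N-2\dot\beta+V\beta)\sqrt\e/\phi$. The remaining bounds follow from
\eqref{eq:GN} with $A=Cx_J$.
\end{proof}

On $[t_1,T]$, define
\[
\Gamma=\lambda s_r+2\mu(\alpha\beta-\gamma^2)+ns_\theta .
\]
Add the identities \eqref{eq:sos} for $k=0$, $a=\phi$ and for $k=1$, $b=\beta$, in which
all squares vanish. Subtract those for $k=0$, $a=\sqrt\e$ and for $k=1$, $b=\gamma$. The
result is
\begin{equation}\label{eq:Gamma}
\begin{aligned}
\dot\Gamma&=\dot\alpha^2+\dot\phi^2+2\dot\beta^2+Us_r+Vs_\theta+\mathcal R,\\
\mathcal R&=\e\lambda^2+\gamma^2(\lambda+\mu)^2+2\gamma^2(1-\mu)\nu^2 .
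\end{aligned}
\end{equation}
We have $\e\lambda^2+\gamma^2(\lambda+\mu)^2\ge\e\gamma^2\mu^2$ and
$2(1-\mu)\ge-\mu^2/2$. By \eqref{eq:i2}, after increasing $t_1$,
\begin{equation}\label{eq:R}
\mathcal R\ge\e\gamma^2\mu^2(1-C\omega^{-1/4})\ge0 .
\end{equation}
Since $Us_r+Vs_\theta=(U^2+V^2-U+V)/w$, it follows that $\dot\Gamma\ge X-1/w$.

\begin{proposition}\label{prop:decay}
Let $T\ge t_1+10$. Then
\begin{equation}\label{eq:decay}
x_{[t-1,t]}^2\le Ce^{-2t}\quad\text{for }t_1+5\le t\le T-4,\qquad
x_{[T-6,T]}^2\le Ce^{-3T/2}.
\end{equation}
Moreover, $|\mu|\le C\omega^{-1/4}$ on $[t_1+10,T]$.
\end{proposition}
\begin{proof}
Eliminating $n$ by \eqref{eq:ric}, we have
\[
\Gamma=\lambda s_r+\mu\dot s_\theta+\big(-\dot\mu+\mu-\lambda\mu+2(1-\mu)\nu\big)s_\theta .
\]
Let $\zeta$ be a cutoff function with $|\dot\zeta|+|\ddot\zeta|\le C$, such that
$\dot\zeta$ is supported in $J\subset[t_1,T]$ and vanishes at its endpoints. We integrate
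the term with $\dot\mu$ by parts, and use $\|s_\theta\|_\infty$ for the cubic terms. Lemma
\ref{lem:interp} gives
\begin{equation}\label{eq:cut}
\Big|\int_J\dot\zeta\,\Gamma\Big|\le C\e\Omega^{-1/4}x_J^2 .
\end{equation}
Now multiply $\dot\Gamma\ge X-1/w$ by $\zeta$ and integrate. If $J$ is obtained by
extending $J'$ by one unit at both ends, we get
\[
x_{J'}^2\le C\Omega^{-1/4}x_J^2+C\Omega^{-1}.
\]
Four applications prove the first bound in \eqref{eq:decay}.

If $J'=[T-j,T]$ and $J=[T-j-1,T]$, we take $\zeta=1$ on $J'$. There is then a boundary term
$\Gamma(T)=s_\theta(T)\le C\e\Omega^{-3/8}x_{J'}$. By Young's inequality,
\[
x_{J'}^2\le C\Omega^{-1/4}x_J^2+C\Omega^{-3/4}.
\]
Three applications prove the second bound. The estimate for $\mu$ follows from
\eqref{eq:i3}.
\end{proof}

\subsection{The limit of small deficits}

\begin{proposition}\label{prop:limit}
There is $\Delta_0\in(0,2^{-1/2}]$ such that, for $\Delta\le\Delta_0$ and all $h>0$, the
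hypotheses of Lemma \ref{lem:reduction} hold after possibly replacing $\beta$ by $-\beta$.
Moreover, $m_\e(T)/\e\to m_0(T)$ as $\e\to0$, for each fixed $T$.
\end{proposition}
\begin{proof}
Take any sequences $\e_j\to0$ and $T_j\in\R$, with corresponding radial minimizers. It
suffices to verify the hypotheses along a subsequence. We mostly omit the index $j$.

\textbf{Step 1.} Bounds. We may assume that one of two cases occurs.

\emph{Case A: $T_j$ is bounded above.} We translate $t$, so that the domain is
$(-\infty,0]$ and $\omega=\delta_je^{2t}$, with $\delta_j=e^{2T_j}\to\delta\in[0,\infty)$.
We set $t_0=0$.

\emph{Case B: $T_j\to\infty$.} We set $\delta_j=\delta=1$. We let $t_0\ge1$ be arbitrary,
allow constants to depend on $t_0$, and take diagonal subsequences.

In both cases $\int_{-\infty}^{t_0}L\le C\e\delta_j$. In Case A this follows from the
competitor $\beta=1$, $\phi=0$, and in Case B from Lemmas \ref{lem:energy} and
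\ref{lem:interp}. So, on $(-\infty,t_0)$, the function $s/\e$ is bounded in
$L^2(e^{2t}\d t)$, and $\phi/\sqrt\e$ and $\dot\beta/\sqrt\e$ are bounded in $H^1$. In
particular,
\begin{equation}\label{eq:tail}
\|S\|_{L^1(-\infty,t)}+\|S\|_{L^2(-\infty,t)}\le Ce^t\qquad\text{for }t\le t_0 .
\end{equation}
After a change of sign, $\beta\to1$ locally uniformly. Also, $|\alpha|+|\beta|\le C(1+|t|)$.

\textbf{Step 2.} Uniform convergence of $\beta$. Let
$F(t)=\int_{-\infty}^t(S_r\alpha+S_\theta\beta)$. By \eqref{eq:EL}, we have
$\dot\alpha+N-\beta=F$, and hence
\begin{equation}\label{eq:beta}
(\partial_t^2-4)\dot\beta=S_r\alpha-F .
\end{equation}
In Case A, $F(0)=0$ by \eqref{eq:BC}. By \eqref{eq:tail}, the right hand side of
\eqref{eq:beta} has norm at most $Ce^{t/2}$ in $L^2(t-1,t)$. So $\dot\beta$ is bounded in
$H^2(-\infty,t_0)$. The Dirichlet Green's function of $\partial_t^2-4$ on $(-\infty,t_0)$
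gives $|\dot\beta|\le Ce^{t/2}$. Since $\dot\beta\to0$ in $H^1$, we conclude that
$\dot\beta\to0$ in $L^1$ and in $W^{1,\infty}$. Thus
\begin{equation}\label{eq:unif}
\beta\to1,\quad\dot\beta\to0,\quad\dot\alpha\to0\qquad\text{uniformly on }(-\infty,t_0].
\end{equation}

\textbf{Step 3.} The limit equations. Let $\sigma$ and $\psi$ be the weak limits of $s/\e$
and $\phi/\sqrt\e$, and let $S^0=\delta e^{2t}\sigma$ be that of $S$. We check
\eqref{eq:vk} for $\sigma$, $\psi$ and $S^0$. The first equation is the limit of
$\ddot\phi=U\phi$, and the second is the limit of \eqref{eq:beta}. For the third, note that
$\kappa\le C\e$. Hence $2\beta\dot\beta=\e+s_r-s_\theta-\kappa$ is $O(\e)$ in
$L^2_{\rm loc}$, and $\dot\beta^2/\e\to0$ in $L^1_{\rm loc}$. So we may pass to the limit in
\[
(\phi^2+\dot\beta^2)/\e=1+(s_r-s_\theta-\dot s_\theta)/\e .
\]
In Case A, the conditions \eqref{eq:vkbc} and $Q_0\ge0$ pass to the limit too. In Case B,
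$\psi$ is bounded and nonzero by Lemma \ref{lem:interp}. In both cases, the solution
$\chi^0$ of \eqref{eq:volterra} for $S^0$ is positive. We set $q=\dot\chi^0/\chi^0$.

By \eqref{eq:volterra}, \eqref{eq:tail}, Gronwall's inequality and the Arzel\`a--Ascoli
theorem, $e^{-t}(\chi,\dot\chi)$ converges to $e^{-t}(\chi^0,\dot\chi^0)$ uniformly on
$(-\infty,t_0]$. With \eqref{eq:unif}, this gives
\begin{equation}\label{eq:mulim}
\lambda\to q,\qquad\mu\to-q\qquad\text{uniformly on }(-\infty,t_0].
\end{equation}
In Case B, Proposition \ref{prop:decay} now shows that $q\to0$ as $t\to\infty$.

\textbf{Step 4.} Conclusion. For large $j$ we have $\inf\beta>0$, by \eqref{eq:unif} and
Lemma \ref{lem:interp}.

Suppose that $\psi\equiv0$, so that we are in Case A. Then $S^0_\theta\ge-1$ and
$\inf q>-1$. For $\delta>0$ this is Proposition \ref{prop:max}(i). For $\delta=0$ we have
$S^0=0$ and $q=1$. So $\mu<1$ for large $j$. By \eqref{eq:tail} and the compact embedding
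of $H^1$ into $L^4$ on bounded intervals,
\[
\int(S_\theta-S_\theta^0)b^2=o(1)\|b\|_{H^1}^2\qquad\text{uniformly in }b .
\]
Hence (a) holds for large $j$.

Suppose that $\psi\not\equiv0$. Then $\delta>0$ by the energy bound, and $\lambda$ vanishes
at the right endpoint for large $j$. By Proposition \ref{prop:max}(ii), $|q|<1$. Choose
$t_-\le-1$ with $q\ge\frac34$ on $(-\infty,t_-+1]$. In Case B, choose $t_0$ so large that
$|\mu|\le\frac12$ on $[t_0,T_j]$, by Proposition \ref{prop:decay}. Then \eqref{eq:mulim}
gives $\mu<1$ and (b) for large $j$.

\textbf{Step 5.} Convergence of energies. Let $T$ be fixed. With $\xi=(\sigma_\theta-1)/2$,
Step 3 and lower semicontinuity give $m_0(T)\le E_0(\xi,\psi)\le\liminf m_\e(T)/\e$. For
the reverse inequality, use the competitors $\beta=1+\e\xi$, $\phi=\sqrt\e\,\psi$ with
arbitrary $\xi,\psi\in C_c^\infty((-\infty,T])$. Such pairs are dense in the domain of
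$E_0$.
\end{proof}

\subsection{The boundary layer}

\begin{proposition}\label{prop:layer}
Let $\Lambda=(\gamma^2e^{2T}/2)^{1/4}$. There are constants $d_\e$ such that, as
$T\to\infty$,
\[
m_\e(T)/\e=T+d_\e-\big(\tfrac12+o(1)\big)\gamma^2\Lambda^{-3},
\]
uniformly in $0<\e\le\frac12$.
\end{proposition}
\begin{proof}
\textbf{Step 1.} The derivative of $m_\e$. After translating $T$ to $0$, the functional is
affine in $e^{2T}$. So $m_\e$ is a concave function of $e^{2T}$, and $m_\e'(T)=2\int M$ for
almost every $T$. By \eqref{eq:EL}, the function
\[
H=\dot\alpha^2+\dot\phi^2+2Z\dot\beta+2\dot\beta^2-\e-s_r+s_\theta-M
\]
satisfies $\dot H=-2M$, and $H\to0$ at $-\infty$. Let $\Omega=e^{2T}$ and $J=[T-6,T-5]$. By
\eqref{eq:decay} and Lemma \ref{lem:interp}, we have $\int_JH=-\e+O(\e/\Omega)$ and
$\int_JM=O(\e/\Omega)$. Therefore
\begin{equation}\label{eq:mprime}
m_\e'(T)=\e+2\gamma^2\e\Lambda^{-3}\hat M+O(\e/\Omega),\qquad
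\hat M=\frac{\Lambda^3}{\gamma^2\e}\int_{T-5}^TM .
\end{equation}
We will show that $\hat M\to\frac38$ along every sequence with $T\to\infty$ and
$\e\in(0,\frac12]$. Since $\Lambda^{-3}$ is proportional to $e^{-3T/2}$, the proposition
then follows by integrating \eqref{eq:mprime}.

\textbf{Step 2.} Blow-up. We may assume that $\beta>0$ on $[T-6,T]$. Let
$\tau=\Lambda(t-T)\in[-5\Lambda,0]$, and
\[
f_1=\frac{\Lambda^3s_\theta}{\gamma^2\e},\quad
f_2=\frac{2\Lambda^2}{\gamma\e}\Big(\frac\alpha{\sqrt{1+s_r}}-\gamma\Big),\quad
f_3=-\frac{\Lambda W}{\gamma\sqrt\e},\quad f_4=\frac N\gamma .
\]
With a prime denoting $\partial_\tau$, we compute
\begin{align*}
f_1'&=\frac{\beta\sqrt{1+s_r}}\gamma f_2+O\Big(\frac{\Lambda^2|s|}\e\Big),&
f_2'&=\frac{2\phi}{\sqrt\e\,(1+s_r)^{3/2}}f_3,\\
f_3'&=-\frac\phi{\sqrt\e}\Big(f_4-\frac{2\dot\beta}\gamma\Big),&
f_4'&=\frac{2\omega\beta}{\Omega\gamma}f_1+\frac{Z-\beta}{\gamma\Lambda}.
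\end{align*}
By \eqref{eq:decay} and Lemma \ref{lem:interp}, the functions $f_1,f_1',f_3,f_4$ and
$\Lambda^3s/\e$ are bounded in $L^2(\mathrm d\tau)$. By the first equation, so is $f_2$.
Using \eqref{eq:i2}, we see that a subsequence converges locally uniformly to a solution in
$L^2(-\infty,0)$ of
\[
f_1'=f_2,\qquad f_2'=2f_3,\qquad f_3'=-f_4,\qquad f_4'=2f_1 .
\]
By \eqref{eq:BC}, the limit satisfies $f_3(0)=0$ and $f_4(0)=1$. The only such solution has
$f_1=e^\tau\cos\tau$ and $f_3=-e^\tau\sin\tau$. For it, $f_1(0)=1$,
$\int f_1^2\d\tau=\frac38$ and $\int f_3^2\d\tau=\frac18$.

\textbf{Step 3.} Convergence of $\hat M$. Since $\hat M\ge\int(\omega/\Omega)f_1^2\d\tau$,
we have $\liminf\hat M\ge\frac38$. For the upper bound, we use \eqref{eq:cut} on $J$ and
$\dot\Gamma\ge-1/w$ to get
\[
\int_{T-5}^T\dot\Gamma\le s_\theta(T)+O(\e/\Omega).
\]
In \eqref{eq:Gamma} we insert $Us_r+Vs_\theta=2M+s_r-s_\theta$, the inequality
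$\dot\alpha^2+\dot\phi^2\ge W^2/(1+s_r)$, and the bound $\mathcal R\ge(1-o(1))W^2$ from
\eqref{eq:R}. Note that $\int_{T-5}^T|s|\le C\e\Lambda^{-7/2}$. Dividing by
$\gamma^2\e\Lambda^{-3}$, we obtain
\[
2\hat M+(2-o(1))\int f_3^2\d\tau\le f_1(0)+o(1).
\]
Hence $\limsup\hat M\le\frac12-\frac18=\frac38$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Symmetry, uniqueness and \eqref{eq:stab} follow from Proposition \ref{prop:limit} and Lemma
\ref{lem:reduction}. In particular, $\min\Ihd=2\pi h^2m_\e(T)$. Since
$\Lambda=(\gamma\Delta/h)^{1/2}$, Proposition \ref{prop:layer} gives \eqref{eq:exp}, with
\begin{equation}\label{eq:c}
c(\Delta)=2\pi\Delta^2\big(\log(\sqrt2\Delta)+d_\e\big).
\end{equation}
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:3}]
The error in Proposition \ref{prop:layer} is uniform in $\e$, and $m_\e(T)/\e\to m_0(T)$
for each $T$. Hence $d_\e$ has a limit $d_0$ as $\e\to0$, and
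\[
m_0(T)=T+d_0-\big(\tfrac12+o(1)\big)(e^{2T}/2)^{-3/4}\qquad\text{as }T\to\infty .
\]
By Section \ref{sec:vk}, $\min\vk=2\pi\Delta^2h^2m_0(T)$. This gives \eqref{eq:expvk} with
$c_0=2\pi(\log\sqrt2+d_0)$. The statements about $c(\Delta)$ follow from
$\min\Ihd\ge\min\vk$ and from \eqref{eq:c}.
\end{proof}

\end{document}
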